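# Hidden cliques are hard to rule out with resolution and cutting planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sufficiently sparse random graph on $N$ vertices has no $k$-clique, and exhaustive search certifies this in $N^{O(k)}$ steps. Whether resolution can do substantially better is a long-standing question in proof complexity. Previous lower bounds required a restricted form of resolution, a binary encoding of the problem, or a clique size much larger than $\log N$.

We prove that for $G\sim G(N,p)$ with $N^{-O(1/k)}\le p\le 1/2$, every resolution proof that $G$ has no $k$-clique has $N^{k/\operatorname{polylog}k}$ lines. The same bound holds for cutting planes with arbitrary coefficients. In particular, neither system has polynomial-size proofs that $G(N,1/2)$ has no clique of size $3\log_2N$. The proof rests on a dichotomy resembling one used by Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer for sum-of-squares: either a high-entropy imitation of a planted solution exists, or there is a simple obstruction. We apply such a dichotomy once for every line of the proof.

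## 1 Introduction

Much of the evidence that planted problems are hard comes from lower bounds against convex relaxations. For planted clique, Barak et al. [BHK+16] showed that low-degree sum-of-squares (SoS) cannot certify that a random graph has no large clique. Hopkins et al. [HKP+17] then showed that, for a wide class of planted problems, SoS is no stronger than spectral algorithms built from low-degree polynomials.

Exact solvers for clique work differently. They branch, learn clauses and add cuts, reusing what they have derived. Their reasoning is modeled by the *resolution* and *cutting planes* proof systems. A short proof in these systems may be tailored to the graph, and its lines may involve all the variables, so degree lower bounds do not rule it out.

Beyersdorff, Galesi, Lauria and Razborov [BGLR12] asked whether resolution has short proofs that a graph has no $k$-clique. The question is raised again in [LN15, ABR+21]. Its average-case form is the subject of this paper.

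> *Can resolution or cutting planes certify in polynomial size that a random graph has no $k$-clique?*

We show that they cannot, and that exhaustive search is optimal up to a factor $\operatorname{polylog}k$ in the exponent.

### 1.1 Nearly tight lower bounds for clique

**Problem 1.1 (Clique refutation).** Given a graph $G$, refute the following system in $0/1$ variables $y_v$:
$$\sum_v y_v\ge k,\qquad y_u+y_v\le1\quad\text{for all distinct non-adjacent }u,v.$$

The same statement has two standard CNF encodings, unary and binary, which we recall in Section 6.

**Theorem 1.2.** For every $\xi\ge1$ there is $k_0$ such that the following holds. Let $k=k(N)\ge k_0$ and $N^{-\xi/k}\le p\le1/2$. With probability $1-o(1)$ over $G\sim G(N,p)$, every cutting planes refutation of Problem 1.1, and every resolution or cutting planes refutation of either CNF encoding, has at least
$$N^{k/(\log_2k)^{18}}$$
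lines. There is no restriction on the coefficients or on the shape of the proof.

Two cases are of particular interest. In both, the graph has no $k$-clique with high probability, by the first moment method.

- For $p=1/2$ and $k=\lceil3\log_2N\rceil$, refutations need $N^{\log N/(\log\log N)^{O(1)}}$ lines.
- For constant $k$ and $p=N^{-3/k}$, the exponent tends to infinity with $k$. So there are no refutations of size $f(k)N^{O(1)}$, for any function $f$.

To our knowledge, no superpolynomial bound was known for general resolution on the unary encoding in either case. The theorem has two limitations. It does not reach the conjectured exponent $\Omega(k)$, and its hypothesis forces $k=O(\log N)$. We have not optimized the constant $18$.

### 1.2 High entropy or a small obstruction

The argument of [HKP+17] has two ingredients. A convex program searches for a high-entropy pseudodistribution that imitates the planted distribution, and its failure produces a dual object. A random restriction lemma then shows that averaging over a random subset, unlikely to contain any given large set, suppresses high-degree terms. Each resembles a step of our proof.

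Divide the $k$ positions of the clique among $r$ *parties*, where $r$ is a large constant. Cliques of size $k/r$ are plentiful, so each party has true solutions. A *witness* for a line of the proof imitates a planted clique violating that line. It consists of a small clique, the *core*, and one high-entropy distribution per party on solutions compatible with the core. Axioms have no witnesses, while the final contradiction has one.

Passing a witness from a line to one of its premises costs entropy, which must be regained. For this we try to pack the witnesses of the line into a high-entropy mixture. If this fails, a tiny set of one party's solutions meets every witness, and we delete it. If it succeeds, we extract a fresh witness from the mixture. A short proof deletes too little to destroy the witness for its last line.

The extraction needs a mixing lemma: the relative density of the planted distribution, averaged over a sufficiently spread choice of core, is close to $1$. A given vertex is compatible with about a $p^{k/r}$ fraction of another party's solutions. We can afford to make the core only slightly more than $p^{-k/r}$-spread, so the lemma has to work almost at this threshold.

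### 1.3 Related work

**On proofs that there is no clique.** Bounds of $N^{\Omega(k)}$ are known for tree-like resolution [BGL13] and for regular resolution [ABR+21]; the latter is the closest earlier result. For general resolution, [BIS07] and [Pan21] give strong bounds when $k$ is polynomially large, but nothing superpolynomial when $k=O(\log N)$. The binary encoding is known to be hard for resolution [LPRT17], and for cutting planes on much denser graphs [REG+26]. De Rezende, Potechin and Risse [RPR23] use pseudo-calibration to prove a bound for Sherali–Adams with bounded coefficients. That system is not known to simulate resolution.

**On general relaxations.** Size lower bounds for semidefinite extended formulations [LRS15, KL26] concern a feasible region chosen before the instance. They do not apply to a proof chosen after the graph.

**On techniques.** Deleting a few inputs at each line, working from the axioms upward, comes from bottleneck counting [HC99, Sok24] and dag-like lifting [GGKS20]. Those arguments use two parties. We restore entropy by the density-restoring partition of [GPW17], and we use spread measures in the sense of [ALWZ21]. The need to keep a distribution spread after conditioning also arises in [CFK+21]. Splitting a threshold set at medians is a standard device in real communication complexity; see [Joh98].

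### 1.4 Organization

Section 2 sets up the framework and states the main theorem for deterministic graphs. Section 3 proves the mixing lemma, and Section 4 treats mixtures of witnesses. Section 5 proves the main theorem, and Section 6 derives Theorem 1.2. Routine counting is in Appendix A.

**Notation.** We write $u\sim v$ for adjacency and $\Gamma(Y)$ for the common neighborhood of $Y$. If $P$ is a nonnegative measure on vertex sets, $P[R]$ is the total mass of the sets containing $R$. Its *spread norm* is
$$\|P\|_{(\kappa)}=\max_R\kappa^{|R|}P[R],$$
where the maximum includes $R=\emptyset$. Inequalities between measures are pointwise.

## 2 Local Encodings and Regular Distributions

### Refutations

A *refutation* of a system of linear inequalities in $0/1$ variables is a sequence of linear inequalities with real coefficients, called *lines*, ending in $0\ge1$. Each line is an axiom, or holds for every $0/1$ assignment that satisfies some two earlier lines. This is semantic cutting planes. It contains ordinary cutting planes, and it contains resolution when clauses are written as inequalities.

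Fix disjoint *blocks* $V_1,\dots,V_k$ of $n$ vertices each. A *tuple* chooses one vertex from every block.

**Definition 2.1.** A system is a *local encoding* if every tuple determines a $0/1$ assignment such that:

1. each variable depends on at most one coordinate of the tuple;
2. each axiom either holds for all tuples, or fails only on tuples containing some fixed pair of distinct non-adjacent vertices.

### Main theorem

Let $k=rm$, and divide the blocks into $r$ *parties* of $m$ blocks each.

**Definition 2.2.** The graph is *typical* if, for every set $Y$ of at most $2m$ vertices from the blocks and every block $V_i$ disjoint from $Y$,
$$|V_i\cap\Gamma(Y)|=(1\pm n^{-2/5})\,np^{|Y|}.$$

**Theorem 2.3.** For every $r\ge2$ there is $k_0$ such that the following holds. Suppose that $k=rm\ge k_0$, $p\le1/2$, $p^m\ge n^{-1/40}$, and the graph is typical. Then every refutation of a local encoding has more than $\frac12n^{k/L^{17}}$ lines, where $L=\lceil\log_2k\rceil+1$.

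### Parameters

Throughout Sections 2–5 we assume these hypotheses and set
$$\eta_0=L^{-2},\quad\delta=L^{-3},\quad Q=L^6,\quad J=\lfloor k/L^6\rfloor,\quad D=\lfloor k/L^{14}\rfloor,\quad g=k/L^{17},$$
$$\gamma=L^2/k,\qquad\Lambda=n^\gamma,\qquad\kappa=p^{-m}n^\delta.$$
We take $k_0$ large enough for all comparisons between $r$, powers of $L$, and $k$ that appear below. The hypotheses give $n\ge2^{40m}$ and
$$k/p\le p^{-L}\le\Lambda,\qquad n^{\eta_0\delta/4}\ge\Lambda^3\ge k^3,\qquad\kappa n^\delta\le\sqrt n.$$

### Cores

A *transversal* is a set with at most one vertex in each block. A *core* is a transversal clique with at most $D$ vertices in each party. A block is *free* for a core if it does not meet the core.

For a party $j$ and a core $C$, let $\Omega_j(C)$ consist of the sets $x$ that have exactly one vertex in each block of party $j$, no other vertices, and for which $x\cup C$ is a transversal clique. Let $\nu_j^C$ be uniform on $\Omega_j(C)$. We omit $C$ when it is empty.

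**Lemma 2.4.** Let the core $C$ have $c$ vertices in party $j$ and $f$ vertices outside it.

(a) For $R$ contained in the free blocks of party $j$,
$$\nu_j^C[R]\le2n^{-|R|}p^{-\binom{|R|}2-|R||C|}.$$
If $|R|\le2J$, then $\nu_j^C[R]\le n^{-(1-\eta_0/2)|R|}$.

(b) $\nu_j(\Omega_j(C))\le2n^{-(1-\eta_0/2)c}p^{mf}$.

(c) If $C\cup T$ is a core and $T$ is disjoint from $C$ and from party $j$, then $|\Omega_j(C\cup T)|/|\Omega_j(C)|$ is within a factor $2$ of $p^{(m-c)|T|}$.

The proof is in Appendix A.

**Definition 2.5.** A probability distribution $\mathcal D$ on $\Omega_j(C)$ is *$(\eta,\Delta)$-regular for $C$* if:

1. $\mathcal D[R]\le n^{-(1-\eta)|R|}$ for every $R$ disjoint from $C$ with $|R|\le J$;
2. $\mathcal D\le n^\Delta\nu_j^C$.

The parameters are *admissible* if $\eta_0\le\eta\le1/(10L)$ and $\Delta\le J/(20L)$.

For $\eta\ge\eta_0$, conditioning on an event of probability at least $1/2$ turns an $(\eta,\Delta)$-regular distribution into a $(2\eta,\Delta+1)$-regular one.

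## 3 Averaging the Planted Density

In this section we fix a party, a core $C$, and a distribution $\mathcal D$ for this party that is $(\eta,\Delta)$-regular for $C$ with admissible parameters. We omit the index of the party. We write $u_i$ for the vertex of $x\in\Omega(C)$ in block $i$, and $\|\cdot\|_Q$ for the norm of $L^Q(\mathcal D)$.

A *foreign set* is a transversal of at most $rD$ vertices lying in free blocks of the other parties. For a set $I$ of free blocks of our party and a nonnegative measure $P$ on foreign sets, define
$$W_I(T,x)=\prod_{b\in T}\prod_{i\in I}\frac{\mathbf 1[b\sim u_i]}p,\qquad Z_{P,I}(x)=\sum_TP(T)W_I(T,x).$$
The function $W_I$ is the relative density obtained by planting all edges between $T$ and these vertices of $x$.

**Lemma 3.1 (Mixing).** For all $P$ and $I$,
$$\|Z_{P,I}-P[\emptyset]\|_Q\le\|P\|_{(\kappa)}/k.$$

*Proof.* We induct on $|I|$. The case $I=\emptyset$ is trivial. By scaling, assume $\|P\|_{(\kappa)}=1$.

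**Partial planting preserves spread.** For $U\subsetneq I$, put
$$a_U(x)=\max_R\ n^{\delta|R|/2}\sum_{T\supseteq R}P(T)W_U(T,x).$$
Let $P^R$ be the measure that gives $T\setminus R$ mass $P(T)$ for each $T\supseteq R$. Then $\|P^R\|_{(\kappa)}\le\kappa^{-|R|}$, so induction gives $\|Z_{P^R,U}\|_Q\le2\kappa^{-|R|}$. The sum in the definition of $a_U$ equals $W_U(R,x)Z_{P^R,U}(x)$, and $W_U(R,x)\le p^{-m|R|}$. Bounding the maximum by a sum,
$$\|a_U\|_Q^Q\le2^Q\sum_{t\ge0}(kn)^tn^{-\delta Qt/2}\le3^Q.$$
Together with the trivial pointwise bound, this gives
$$\|a_U\|_Q\le3,\qquad a_U\le p^{-rD|U|}.\tag{3.1}$$

**An expansion sorted by degree.** For a set $B$ of blocks, define
$$\chi_{i,B}(T,x)=\prod_b\left(\frac{\mathbf 1[b\sim u_i]}p-1\right),$$
where $b$ ranges over the vertices of $T$ in the blocks of $B$. If $T$ misses a block of $B$, set $\chi_{i,B}=0$. Then $|\chi_{i,B}|\le p^{-|B|}$ and $W_{\{i\}}=\sum_B\chi_{i,B}$.

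Write $\Phi_i=W_{\{i\}}-1$. Expand $\prod_{i\in I}(1+\Phi_i)$, and group the subsets of size at least $J$ by their $J$ largest elements:
$$W_I-1=\sum_{1\le|S|<J}\ \prod_{i\in S}\Phi_i+\sum_{|S|=J}\ \prod_{i\in S}\Phi_i\prod_{i\in I,\ i<\min S}W_{\{i\}}.$$

Fix $S$ and put $s=|S|$. Expand each $\Phi_i$, $i\in S$, as a sum over sets $B_i$ with $1\le|B_i|\le rD$. The *class* of $i$ is the largest power of two not exceeding $|B_i|$. There are at most $L$ classes. Let $d$ be the smallest class that occurs at least $s/L$ times.

Whether a given $d$ has this property depends only on the indices with $|B_i|<2d$ and on their sets $B_i$. With these fixed, we may sum freely over $|B_i|\ge2d$ for each remaining index. That sum is $W_{\{i\}}-\sum_{|B|<2d}\chi_{i,B}$.

Multiplying out, $Z_{P,I}-P[\emptyset]$ becomes a sum, with signs, of functions
$$F(x)=\sum_TP(T)\,W_U(T,x)\prod_{i\in S'}\chi_{i,B_i}(T,x).\tag{3.2}$$
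Each has the following properties:

- $U$ and $S'$ are disjoint, $S'\subseteq S$, and $U\cup S'=S$ if $s<J$.
- $|B_i|<2d$ for all $i\in S'$.
- There is $S_*\subseteq S'$ of size $s_*\ge s/L$ such that $|B_i|\ge d$ for all $i\in S_*$.

For given $s\le J$ and $d\le rD$, there are at most $k^s(1+2k^{2d})^s\le\Lambda^{5ds}$ such functions.

**A high moment of one term.** Fix $F$, write $a=a_U$, and put
$$q=2\left\lceil\max\{Q,\ s_*/(\delta d)\}\right\rceil.$$
Our parameters give $q\le k$ and $2dq\le8k/L^3\le m/2$. If $a(x)=0$ then $F(x)=0$, and we set $F/a=0$ there.

Let $I'=(U\cup S')\setminus S_*$. Define a reference distribution $\rho$ on the coordinates $U\cup S'$ as follows. Choose a uniform clique $y\subseteq\Gamma(C)$ with one vertex in each block of $I'$. Then choose $u_i\in V_i\cap\Gamma(C\cup y)$ uniformly and independently for $i\in S_*$.

Fix $y$, which determines $a$. Write
$$F=\sum_T\sigma(T)\prod_{i\in S_*}\chi_{i,B_i}(T,x),\qquad|\sigma(T)|\le\Lambda^{2ds}P(T)W_U(T,y).$$
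Then
$$\mathbb E[F^q\mid y]=\sum_{T_1,\dots,T_q}\ \prod_{l=1}^q\sigma(T_l)\prod_{i\in S_*}\ \mathbb E_{u_i}\prod_{l=1}^q\chi_{i,B_i}(T_l,x).\tag{3.3}$$
Every inner expectation is at most $\Lambda^{2dq}$ in absolute value. Consider a nonzero summand, and say that $i\in S_*$ *cancels* if some vertex in a block of $B_i$ belongs to exactly one $T_l$.

Suppose that $i$ cancels. Expand its inner product into at most $2^{2dq}$ monomials, with coefficients at most $p^{-2dq}$. Each monomial is the indicator that $u_i$ is adjacent to a set $M$ of at most $2dq$ foreign vertices. Since $|C\cup y\cup M|\le2m$, typicality shows that it has expectation $p^{|M|}(1\pm3n^{-2/5})$. Replacing these expectations by $p^{|M|}$ amounts to making the edges independent, and then the total is zero because $i$ cancels. So the inner expectation is at most $3n^{-2/5}\Lambda^{2dq}$ in absolute value.

Suppose that $i$ does not cancel, and fix $d$ blocks of $B_i$. Let $R_l$ consist of the vertices of $T_l$ in these blocks that already occur in $T_1,\dots,T_{l-1}$. Every vertex that occurs in these blocks occurs at least twice, so $\sum_l|R_l|\ge dq/2$. Given the earlier sets, there are at most $q^d$ choices for $R_l$. The sets containing $R_l$ have mass at most $an^{-\delta|R_l|/2}$ under $P\cdot W_U$. Hence the total mass of these $q$-tuples is at most $a^q(qn^{-\delta/4})^{dq}$.

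The mass of all $q$-tuples is at most $a^q$. Separating the tuples in which every $i\in S_*$ cancels from the others, (3.3) gives
$$\begin{aligned}\mathbb E_\rho(F/a)^q&\le\Lambda^{2dsq}\Lambda^{2dqs_*}\left[(3n^{-2/5})^{s_*}+s_*(qn^{-\delta/4})^{dq}\right]\\&\le2\Lambda^{6dsq}n^{-2s_*/5}.\end{aligned}\tag{3.4}$$
The last step uses $\delta dq\ge2s_*$.

**Changing the measure.** We claim that the marginal of $\mathcal D$ on $U\cup S'$ is at most $n^{s_*/10}\rho$, and that $a^Q\le n^{s_*/10}$.

If $s<J$, there are exactly $s$ coordinates. Every point in the support of the marginal has $\rho$-probability at least $n^{-s}$ and $\mathcal D$-probability at most $n^{-(1-\eta)s}$. The ratio is at most $n^{\eta Ls_*}\le n^{s_*/10}$. By (3.1),
$$a^Q\le n^{\gamma rDQLs_*}\le n^{s_*/10}.$$

If $s=J$, put $e=|U\cup S'|$. By typicality and (A.1), every point in the support of the marginal has $\rho$-probability at least
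$$\tfrac12n^{-e}p^{-\binom e2-e|C|+\binom{s_*}2}.$$
By Lemma 2.4(a), the ratio is at most $4n^\Delta p^{-s_*^2}$. This is at most $n^{s_*/10}$, because $\Delta\le J/(20L)\le s_*/20$ and $\gamma(J+1)\le1/20$. Finally, (3.1) and $p^{-m}\le n$ give
$$a^Q\le n^{rDQ}\le n^{J/(10L)}\le n^{s_*/10}.$$
This proves the claim.

**Summing the terms.** Apply Hölder's inequality with weight $a^Q$. Since $q$ is even, we may then change the measure to $\rho$ and use (3.1) and (3.4):
$$\|F\|_Q\le\left(\mathbb E_{\mathcal D}[(F/a)^qa^Q]\right)^{1/q}\|a\|_Q^{1-Q/q}\le6\Lambda^{6ds}n^{-s_*/(5q)}.$$
Our parameters satisfy $400\gamma rDLQ\le1$ and $400\gamma J\le\delta$. Therefore
$$\frac{s_*}{5q}\ge\frac1{20}\min\left\{\frac s{LQ},\ \delta d\right\}\ge20\gamma ds,$$
and $\|F\|_Q\le6\Lambda^{-14ds}$. Summing over all terms gives
$$\|Z_{P,I}-P[\emptyset]\|_Q\le\sum_{s,d\ge1}6\Lambda^{-9ds}\le1/k.\qquad\blacksquare$$

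The next lemma is the only consequence of mixing that we need. A regular distribution survives the addition of a spread foreign set to the core.

**Lemma 3.2 (Extension).** Let $P$ be a probability distribution on foreign sets $T$ for which $C\cup T$ is a core, and suppose that $\|P\|_{(\kappa n^\delta)}\le2$. With probability greater than $1-1/r$ over $T\sim P$, some distribution supported inside $\operatorname{supp}\mathcal D$ is $(2\eta,\Delta+1)$-regular for $C\cup T$.

*Proof.* Suppose not, and condition $P$ on failure. Now $\|P\|_{(\kappa n^\delta)}\le2r$, and it suffices to find one $T$ in the support for which the conclusion holds.

Let $I$ be the set of all free blocks of the party. Define the measure $\mathcal D_T(x)=\mathcal D(x)W_I(T,x)$, and let $z_T$ be its mass. By Lemma 3.1, $\mathbb E z_T\ge1-2r/k\ge0.9$.

Call a set $R$ in these blocks, with $1\le|R|\le J$, *heavy for $T$* if
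$$\mathcal D_T[R]>z_Tn^{-(1-3\eta/2)|R|}.$$
At most $k^tn^{(1-3\eta/2)t}$ sets of size $t$ are heavy for any $T$. Let $y_T$ be the $\mathcal D_T$-mass of the $x$ that contain a heavy set. We show that $\mathbb E y_T\le0.1$.

Let $P_R$ be the restriction of $P$ to those $T$ for which $R$ is heavy, and let $M_R$ be its mass. For every $Y$,
$$\kappa^{|Y|}P_R[Y]\le\kappa^{|Y|}M_R^\delta\left(2r(\kappa n^\delta)^{-|Y|}\right)^{1-\delta}\le2rM_R^\delta,$$
where we used $\kappa n^\delta\le n$. Lemma 3.1 thus gives $\|Z_{P_R,I}\|_Q\le4rM_R^\delta$. By Hölder's inequality,
$$\mathbb E y_T\le\sum_R\mathbb E_{\mathcal D}\left[\mathbf 1[R\subseteq x]Z_{P_R,I}(x)\right]\le4r\sum_R\mathcal D[R]^{1-1/Q}M_R^\delta.$$
There are at most $(kn)^t$ sets $R$ of size $t$. Over these sets, regularity and the count of heavy sets give
$$\sum_R\mathcal D[R]\le k^t,\qquad\sum_R\mathcal D[R]M_R\le k^tn^{-\eta t/2}.$$
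Hölder's inequality with weights $1-1/Q-\delta$, $\delta$ and $1/Q$ now yields
$$\mathbb E y_T\le4r\sum_{t\ge1}\left(kn^{1/Q-\eta\delta/2}\right)^t\le4r\sum_{t\ge1}k^{-2t}\le0.1.$$

Hence some $T$ satisfies $z_T/2-y_T\ge1/4$. Remove from $\mathcal D_T$ every $x$ that contains a heavy set. The remaining mass is at least $\max\{z_T/2,1/4\}$. After normalization, every nonempty $R$ disjoint from the core with $|R|\le J$ has probability at most
$$2n^{-(1-3\eta/2)|R|}\le n^{-(1-2\eta)|R|}.$$
By Lemma 2.4(c), $\mathcal D_T\le2n^\Delta\nu^{C\cup T}$. So the normalized distribution is at most $8n^\Delta\nu^{C\cup T}\le n^{\Delta+1}\nu^{C\cup T}$. $\blacksquare$

## 4 High-Entropy Mixtures of Witnesses

Let $\Omega=\Omega_1\times\dots\times\Omega_r$, viewed as a set of tuples. A *threshold set* is a set of the form
$$H=\{x\in\Omega:f_1(x_1)+\dots+f_r(x_r)<\theta\},$$
with arbitrary real functions $f_j$. In a local encoding, the tuples of $\Omega$ that violate a given line form a threshold set.

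We say that a distribution has *level $h$* if it is $(2^h\eta_0,\,2(h+1)D)$-regular. Level $h$ implies level $h+1$. All regularity parameters used below have $\eta_0\le\eta\le2^{2r+1}\eta_0$ and $\Delta\le6rD$, so they are admissible.

**Definition 4.1.** A *witness for $H$* consists of a core $A$ and distributions $\mathcal D_j$ on $\Omega_j(A)$ such that $\prod_j\operatorname{supp}\mathcal D_j\subseteq H$.

For $0\le\ell\le r$, the witness has *type $\ell$* if $\mathcal D_j$ has level $\ell-1$ for all $j\le\ell$, and level $r+\ell$ for all $j>\ell$.

Given sets $E_j\subseteq\Omega_j$, the witness *avoids* $E=(E_1,\dots,E_r)$ if $\operatorname{supp}\mathcal D_j\cap E_j=\emptyset$ for all $j$.

One should think of type $\ell$ as saying that the first $\ell$ parties have had their entropy restored. Fix $H$, $E$ and $\ell\ge1$. Let $\mathcal W$ be the set of witnesses $w=(A^w,\mathcal D_1^w,\dots,\mathcal D_r^w)$ for $H$ that have type $\ell-1$ and avoid $E$.

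**Program 4.2 (Packing).** Choose finitely many weights $\lambda_w\ge0$, $w\in\mathcal W$, subject to
$$\sum_w\lambda_w\mathcal D_\ell^w\le\nu_\ell.$$
The *value* of the solution is $\sum_w\lambda_w$.

This resembles the entropy program of [HKP+17]. A solution of large value is a mixture with bounded density.

**Claim 4.3.** Either Program 4.2 has a solution of value at least $n^{-g}$, or some $E'\subseteq\Omega_\ell$ with $\nu_\ell(E')<n^{-g}$ meets $\operatorname{supp}\mathcal D_\ell^w$ for every $w\in\mathcal W$.

*Proof.* Start with all weights zero, and call $x\in\Omega_\ell$ saturated if its constraint is tight. While some $\mathcal D_\ell^w$ has no saturated point in its support, increase $\lambda_w$ as far as possible. Each step saturates a new point, so the process stops. The set $E'$ of saturated points then meets every support, and $\nu_\ell(E')$ is at most the value. $\blacksquare$

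**Lemma 4.4.** If Program 4.2 has a solution of value at least $n^{-g}$, then $H$ has a witness of type $\ell$ that avoids $E$.

*Proof.* Draw $w$ with probability proportional to $\lambda_w$. Then $\mathbb E\mathcal D_\ell^w\le n^g\nu_\ell$. Put $\eta=2^{r+\ell-1}\eta_0$, the first parameter of party $\ell$ in type $\ell-1$, and put $\Delta_*=\eta_0D/8$. Our parameters satisfy
$$g+2\delta rD+3\le\Delta_*.$$

**Choosing a common core.** For a set $C$ with $c$ vertices in party $\ell$ and $f$ vertices outside it, define
$$\omega(C)=n^{(1-\eta)c}(\kappa n^\delta)^f.$$
Choose $C$ to maximize $\omega(C)\Pr[C\subseteq A^w]$. Then $C$ is a core. Comparing it with $\emptyset$, and with $C\cup R$ for $R$ disjoint from $C$, gives
$$\Pr[C\subseteq A^w]\ge\frac1{\omega(C)},\qquad\Pr[R\subseteq A^w\mid C\subseteq A^w]\le\frac1{\omega(R)}.\tag{4.1}$$

Let $\tau^w$ be the maximum of $f_\ell$ on $\operatorname{supp}\mathcal D_\ell^w$. Let $\tau$ be a median of $\tau^w$ conditioned on $C\subseteq A^w$. Define
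$$\overline{\mathcal D}=\mathbb E\left[\mathcal D_\ell^w\mid C\subseteq A^w,\ \tau^w\le\tau\right].$$
This is a distribution on $\Omega_\ell(C)$, and $f_\ell\le\tau$ on its support.

Let $R$ be a nonempty set in party $\ell$, disjoint from $C$, with $|R|\le J$. For each $w$ we have $\mathcal D_\ell^w[R]\le n^{-(1-\eta)|R\setminus A^w|}$. Sum over the possible values of $R\cap A^w$ and use (4.1):
$$\overline{\mathcal D}[R]\le2\cdot2^{|R|}n^{-(1-\eta)|R|}\le n^{-(1-2\eta)|R|}.$$
By (4.1) and Lemma 2.4(b),
$$\begin{aligned}\overline{\mathcal D}&\le2n^g\,\omega(C)\,\nu_\ell(\Omega_\ell(C))\,\nu_\ell^C\\&\le4n^{g+2\delta f-\eta_0c/2}\,\nu_\ell^C\\&\le n^{\Delta_*-2-\eta_0c/2}\,\nu_\ell^C.\end{aligned}$$
Here the factor $p^{-mf}$ in $\omega(C)$ has canceled the factor $p^{mf}$ from Lemma 2.4(b). Both $\overline{\mathcal D}$ and $\nu_\ell^C$ are probability distributions, so $c\le2\Delta_*/\eta_0=D/4$. Moreover, $\overline{\mathcal D}$ is $(2\eta,\Delta_*-2)$-regular for $C$.

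**Reattaching the other parties.** Now draw $w$ conditioned on $C\subseteq A^w$ and $\tau^w\ge\tau$. Let $T$ be the part of $A^w\setminus C$ outside party $\ell$. By (4.1), its law $P$ satisfies $\|P\|_{(\kappa n^\delta)}\le2$.

Lemma 3.2 provides one such $w$, together with a distribution $\mathcal D^\circ$ inside $\operatorname{supp}\overline{\mathcal D}$ that is $(4\eta,\Delta_*-1)$-regular for $A'=C\cup T$. Keep the distributions $\mathcal D_j^w$ for $j\ne\ell$.

Since $f_\ell\le\tau\le\tau^w$ on $\operatorname{supp}\mathcal D^\circ$, the product of these supports is contained in $H$. All of them avoid $E$.

The core $A'$ is obtained from $A^w$ by deleting at most $D$ vertices of party $\ell$. For $j\ne\ell$, Lemma 2.4(c) shows that this enlarges $\Omega_j(\cdot)$ by a factor at most $2p^{-mD}\le n^D$. Thus $\mathcal D_j^w$ is regular for $A'$, with its first parameter unchanged and its second increased by at most $D$.

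**Restoring the entropy of party $\ell$.** We cut $\mathcal D^\circ$ into pieces. While the remaining mass is at least $1/2$, let $\mathcal D'\le2\mathcal D^\circ$ be the normalized remainder. Among sets $T'$ disjoint from $A'$ with $|T'|\le2J$, choose one maximizing
$$n^{(1-\eta_0)|T'|}\mathcal D'[T'].$$
Remove all remaining $x\supseteq T'$, and call them a piece with label $T'$.

Comparison with the empty set and Lemma 2.4(a) give
$$n^{-(1-\eta_0)|T'|}\le\mathcal D'[T']\le n^{\Delta_*}\nu_\ell^{A'}[T']\le n^{\Delta_*-(1-\eta_0/2)|T'|}.$$
Hence $|T'|\le D/4$, and $A'\cup T'$ is a core.

By maximality, the normalized piece gives probability at most $n^{-(1-\eta_0)|R|}$ to containing any further set $R$ of size at most $J$. Also $\nu_\ell^{A'}[T']\le\mathcal D'[T']$, so the normalized piece is at most $n^{\Delta_*}\nu_\ell^{A'\cup T'}$. It therefore has level $0$ for $A'\cup T'$.

Choose a piece with probability proportional to its mass. The pieces are disjoint and have total mass more than $1/2$. So the law $P'$ of the label satisfies
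$$P'[R]\le2\mathcal D^\circ[R]\le2n^{-(1-4\eta)|R|}$$
for every $R$ contained in a label. In particular, $\|P'\|_{(\kappa n^\delta)}\le2$.

Apply Lemma 3.2, with core $A'$ and law $P'$, to each of the other $r-1$ parties. By a union bound, one label $T'$ works for all of them. Use a piece with this label for party $\ell$, and the distributions given by the lemma for the other parties.

We have only shrunk supports, so the result is a witness for $H$, with core $A'\cup T'$, that avoids $E$. Party $\ell$ has level $0$. For every other party, the first parameter has doubled and the second has grown by at most $D+1\le2D$. Its level has therefore risen by at most one, and the witness has type $\ell$. $\blacksquare$

## 5 Proof of Theorem 2.3

We first show that a witness passes from a line to one of its premises.

**Lemma 5.1.** Let $H\subseteq H_1\cup H_2$ be threshold sets. If $H$ has a witness of type $r$ that avoids $E$, then $H_1$ or $H_2$ has a witness of type $0$ that avoids $E$.

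*Proof.* Write $H_1=\{x:\sum_jf_j(x_j)<\theta\}$, and let $\tau_j$ be a median of $f_j$ under $\mathcal D_j$.

If $\sum_j\tau_j<\theta$, condition each $\mathcal D_j$ on $f_j\le\tau_j$. The product of the supports then lies in $H_1$. Otherwise, condition each $\mathcal D_j$ on $f_j\ge\tau_j$. The product of the supports then misses $H_1$, so it lies in $H_2$.

In both cases every level rises from $r-1$ to at most $r$. $\blacksquare$

*Proof of Theorem 2.3.* Suppose that a refutation has at most $n^g/2$ lines. Identify each line with the threshold set of tuples in $\Omega$ that violate it. Starting from empty sets $E_j$, we process the lines in order and maintain the following invariant:

> No processed line has a witness of type $0$ that avoids $E$.

Enlarging the sets $E_j$ preserves the invariant.

**Axioms.** If no tuple in $\Omega$ violates the axiom, it has no witness. Otherwise, every violating tuple contains a fixed non-adjacent pair $u,v$. In a witness, each of $u$ and $v$ occurs with probability $1$ in its party's distribution. Regularity then forces both into the core. This is impossible, because the core is a clique.

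**Derived lines.** A derived line $H$ is contained in the union of its two premises. By the invariant and Lemma 5.1, it has no witness of type $r$ that avoids $E$.

Proceed through $\ell=r,r-1,\dots,1$. Given that no witness of type $\ell$ avoids $E$, Lemma 4.4 shows that every solution of Program 4.2 has value less than $n^{-g}$. By Claim 4.3, we can add a set of measure less than $n^{-g}$ to $E_\ell$ so that no witness of type $\ell-1$ avoids $E$. After the step $\ell=1$, the invariant holds for $H$.

**The last line.** Each line adds less than $n^{-g}$ to each $\nu_j(E_j)$. So at the end, $\nu_j(E_j)\le1/2$ for every $j$. By Lemma 2.4(a), the uniform distribution on $\Omega_j\setminus E_j$ has level $0$ for the empty core.

Every tuple violates the last line, $0\ge1$. These distributions therefore form a witness of type $0$ for that line, and they avoid $E$. This contradicts the invariant. $\blacksquare$

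## 6 Applications to the Standard Encodings

We now check that Theorem 2.3 applies to the usual formulations of the clique problem.

**Problem 6.1 (Unary encoding).** For $i\in[k]$ and each vertex $v$, a variable $y_{i,v}$ says that position $i$ holds $v$. Clauses require each position to hold exactly one vertex. For $i\ne j$ and each pair $u,v$ that is equal or non-adjacent, there is a clause $\neg y_{i,u}\vee\neg y_{j,v}$.

**Problem 6.2 (Binary encoding).** Each position has $\lceil\log_2N\rceil$ variables that name a vertex. Clauses forbid invalid names. For each two positions and each pair $u,v$ that is equal or non-adjacent, a clause forbids the two positions from naming $u$ and $v$.

**Lemma 6.3.** Problems 1.1, 6.1 and 6.2 are local encodings with respect to any $k'\ge k$ disjoint blocks.

*Proof.* Given a tuple, put its $i$th vertex in position $i$ for $i\le k$, and ignore its other coordinates. For Problem 1.1, set $y_v=1$ exactly for these $k$ vertices.

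Each variable depends on at most one coordinate. The chosen vertices are distinct because the blocks are disjoint. So an axiom can fail only if it forbids a particular non-adjacent pair that the tuple contains. $\blacksquare$

*Proof of Theorem 1.2.* Put $r=\lceil200\xi\rceil$. Let $k'=rm$ be the least multiple of $r$ that is at least $k$. For $k_0\ge r$ we have $k'\le2k$. Fix $k'$ disjoint blocks of size $n=\lfloor N/k'\rfloor$.

The hypothesis gives $k\le\xi\log_2N$, so $n\ge\sqrt N$ for large $N$. Consequently,
$$p^m\ge N^{-2\xi/r}\ge n^{-1/40}.$$

For $Y$ and $V_i$ as in Definition 2.2, the quantity $|V_i\cap\Gamma(Y)|$ is binomial with mean $np^{|Y|}\ge n^{19/20}$. By Chernoff's bound, it leaves the required interval with probability at most $2\exp(-n^{3/20}/3)$. There are $\exp(O(\log^2n))$ choices of $Y$ and $i$. So the graph is typical with probability $1-o(1)$.

By Lemma 6.3 and Theorem 2.3, every refutation has more than $\frac12n^{k'/(\lceil\log_2k'\rceil+1)^{17}}$ lines. For large $k_0$, this is at least $N^{k/(\log_2k)^{18}}$. $\blacksquare$

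## Appendix A. Counting cliques in a typical graph

Let $I$ be a set of blocks of one party. Let $Y$ be a set of vertices from the remaining blocks, with $|Y|+|I|\le2m$. Choose a clique in $\Gamma(Y)$ one block of $I$ at a time, and apply typicality at each step. Since $n\ge2^{40m}$, the number of such cliques is
$$(1\pm n^{-1/3})\,n^{|I|}p^{\binom{|I|}2+|I||Y|}.\tag{A.1}$$

*Proof of Lemma 2.4.* Apply (A.1) with $Y=C$ and with $I$ the $m-c$ free blocks of party $j$:
$$|\Omega_j(C)|=(1\pm n^{-1/3})\,n^{m-c}p^{\binom m2-\binom c2+(m-c)f}.\tag{A.2}$$

For (a), the probability is zero unless $C\cup R$ is a transversal clique. In that case, apply (A.1) with $Y=C\cup R$ and the remaining free blocks, and divide by (A.2). This gives the first bound. The second is trivial for $R=\emptyset$. For $1\le|R|\le2J$, it follows from
$$2p^{-(2J+rD)}\le\Lambda^{4J}\le n^{\eta_0/2}.$$

For (b), divide (A.2) by its value for the empty core:
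$$\nu_j(\Omega_j(C))\le2n^{-c}p^{-\binom c2-cf}p^{mf}.$$
Since $c+f\le rD$, we have $p^{-\binom c2-cf}\le\Lambda^{rDc}\le n^{\eta_0c/2}$.

For (c), divide (A.2) for $C\cup T$ by (A.2) for $C$. $\blacksquare$
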